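# The limiting distribution of character sums, zeta sums and Hecke eigenvalue sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that character sums, zeta sums and Hecke eigenvalue sums, divided by $\sqrt x/(\log\log x)^{1/4}$, converge in law to a Gaussian whose random variance is a mass of critical multiplicative chaos. This holds for almost every length $x$ up to the conductor, and for every subpolynomial length. It gives asymptotic formulae for all moments below the second. We also show that $|L(\frac12+it)|^2dt$ converges to critical chaos in each family.

## 1. Introduction

Let $a$ be a random member of one of the following families, with $Q\to\infty$.

- **(D)** $a(l)=\chi(l)$, where $\chi$ is a uniform nonprincipal character modulo the prime $Q$.
- **(Z)** $a(l)=l^{-i\tau}$, where $\tau$ is uniform in $[Q,2Q]$.
- **(H)** $a(l)=\lambda_f(l)$, where $f$ is a newform of fixed even weight and prime level $Q$, chosen with harmonic weights.

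Write $\mathbb P_Q,\mathbb E_Q$ for the family averages, $L_a$ for the $L$-function of $a$, and
$$S_a(x)=\frac{(\log\log x)^{1/4}}{\sqrt x}\sum_{l\le x}a(l).$$

The model for $a$ is a random multiplicative function $X$ built from independent angles $\theta=(\theta_p)$. In the *complex case*, (D) and (Z), $\theta_p$ is uniform and $X(p^k)=e^{ik\theta_p}$. In the *real case*, (H), $\theta_p$ has the Sato–Tate law and $X(p^k)=\sin((k+1)\theta_p)/\sin\theta_p$. Let $G$ be a standard complex or real Gaussian accordingly, independent of $\theta$. Put
$$E_p(t)=\sum_{k\ge0}\frac{X(p^k)}{p^{k(1/2+it)}},\qquad F_j=\prod_{\log p\le e^j}E_p,\qquad m_j(dt)=\frac{\sqrt j}{2\pi\Pi_j}|F_j(t)|^2dt,$$
where $\Pi_j=\mathbb E|F_j(t)|^2=\prod_{\log p\le e^j}(1-1/p)^{-1}\asymp e^j$. By Proposition 3.1, $m_j$ converges in probability to a measure $m$, the critical chaos, and
$$V=\int\frac{m(dt)}{1/4+t^2}\in(0,\infty)\quad\text{almost surely.}$$

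### Previous results

For the complex model, Harper [H1] found the order of the low moments, and Saksman and Webb [SW] constructed the chaos. Gorodetsky and Wong [GW] proved that $S_X(x)$ converges in law to $\sqrt V G$. For the real model, the order of the low moments is known [HLW, XZ].

For the arithmetic families, Harper [H2] proved $\mathbb E_Q|S_a(x)|^{2q}\ll1$ for fixed $q<1$ and $x\le Q^{1-\varepsilon}$ in (D) and (Z). In [H3] he proved matching lower bounds for $x\le Q^{0.499}$, and announced the full range for (D). Hamdan, Leung and Wong [HLW] proved the upper bound in (H) and conjectured a matching lower bound for $x\le\sqrt Q$. Xu and Zheng [XZ] proved upper bounds in the weight aspect.

To my knowledge, no limit law or low-moment asymptotic was known in any of these families when $x$ is a power of $Q$ strictly between $1$ and $Q$.

### Results

Fix a small $\varepsilon>0$ and let
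$$\mathcal R=[0,(\tfrac12-\varepsilon)\log Q]\cup[(\tfrac12+\varepsilon)\log Q,(1-\varepsilon)\log Q].$$
Let dist denote the bounded Lipschitz distance between laws.

**Theorem 1.** *Let $\mathcal I=[2,\log Q]$, or let $\mathcal I\subset\mathcal R$ be any interval whose length and left endpoint tend to infinity. Let $u$ be uniform in $\mathcal I$.*

*(a) There are numbers $V_Q(a)>0$, independent of $\mathcal I$ and converging in law to $V$, such that*
$$\mathbb E_Q\operatorname{dist}\Big(\mathrm{Law}_u\,S_a(e^u),\ \mathrm{Law}_G\sqrt{V_Q(a)}\,G\Big)\to0.$$

*(b) There is a set $\mathcal E_Q\subset\mathcal I$ of measure $o(|\mathcal I|)$ such that, uniformly for $\log x\in\mathcal I\setminus\mathcal E_Q$,*
$$S_a(x)\Rightarrow\sqrt V\,G,\qquad \mathbb E_Q\Big|\sum_{l\le x}a(l)\Big|^{2q}\sim\mathbb E|G|^{2q}\,\mathbb EV^q\Big(\frac{x}{\sqrt{\log\log x}}\Big)^q \tag{1.1}$$
*for each fixed $0<q<1$.*

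Part (a) is a central limit theorem for the sums of a single typical character or form.

**Theorem 2.** *Let $x\to\infty$.*

*(a) If $x=Q^{o(1)}$, then (1.1) holds with no exceptional set. It also holds for the models $X$.*

*(b) For every $x$ with $\log x\in\mathcal R$ and each fixed $0<q<1$,*
$$3^{q-1}\mathbb EV^q-o(1)\le\mathbb E_Q|S_a(x)|^{2q}\le\mathbb EV^q+o(1).$$

**Theorem 3.** *In each family, in law for the vague topology on $\mathbb R$,*
$$\frac{\sqrt{\log\log Q}}{2\pi\log Q}\,|L_a(\tfrac12+it)|^2\,dt\Rightarrow m.$$

Theorem 2(b) proves the lower bound conjectured in [HLW] for fixed $q$ and $x\le Q^{1/2-\varepsilon}$. It does not cover $x=Q^{1/2+o(1)}$, and I do not remove the exceptional set in Theorem 1(b). Case (Z) of Theorem 3 was conjectured in [SW]. A proof of that case by Harper, Saksman and Webb is announced in [GW], and I claim no priority for it.

### Method

When $x$ is a power of $Q$, orthogonality gives only finitely many moments, so the method of moments cannot prove (1.1). We use just the second and fourth.

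Inserting a barrier in a Perron integral, an idea of Harper [H3], we show that every limit of the process $u\mapsto S_a(xe^u)$ has conditional spectral measure $m(dt)/(\frac14+t^2)$. We then prove that $m$ is almost carried by very short intervals whose centres satisfy no short approximate linear relation. The process is therefore close to a lacunary trigonometric polynomial, and so is Gaussian when $u$ varies. The principle that a thin spectrum forces Gaussian behaviour goes back to Salem and Zygmund and to Foiaş and Strătilă (see [P]).

## 2. Preliminaries

The symbols $\mathbb P$, $\mathbb E$, $\|\cdot\|_r$ refer to the model. Let $\mathcal F_j=\sigma(\theta_p:\log p\le e^j)$. Put $\kappa=0$, $\mathbb D=\mathbb R\setminus\{0\}$ in the complex case, and $\kappa=1$, $\mathbb D=(0,\infty)$ in the real case. Throughout,
$$c=\tfrac1{10},\qquad \ell(t)=1+\lfloor|\log|t||\rfloor,\qquad \phi^\dagger(t)=\overline{\phi(-t)}.$$

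### Orthogonality

Split (D) by parity, and split (Z) into $\lfloor\log Q\rfloor$ equal intervals. We work with an arbitrary sequence of these subfamilies. The conclusions are then uniform over subfamilies and can be averaged.

There are angles $\theta(a)$ at which $X(l)=a(l)$ for all $l<Q$; in (H) this uses Deligne's bound. Any function of $\theta$ can thus be evaluated on the family.

A *polynomial of type $(M_1,M_2)$* is a linear combination of the $X(l_1)\overline{X(l_2)}$ with $l_i\le M_i$. Its *length* is $M_1M_2$. Types multiply under products. If $P_1,P_2$ have a common type of length $M<Q/2$, then
$$\mathbb E_QP_1\overline{P_2}=\mathbb EP_1\overline{P_2}+O\big(MQ^{-1}(\log Q)^3\|P_1\|_2\|P_2\|_2\big). \tag{2.1}$$

In (D) this is orthogonality, with the principal character bounded trivially. In (Z) it is the Montgomery–Vaughan mean value theorem, since distinct frequencies $\log(l_1/l_2)$ are $1/M$-separated. In (H) it is [HLW, Lemma 2.5], once oldforms are removed. The oldforms span a space of bounded dimension, with an orthonormal basis whose normalised coefficients are $O(d(l)Q^{-1/2})$ for $l<Q$ [ILS, §2]. They therefore fit in the error term.

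In particular, $\theta(a)\Rightarrow\theta$.

### Euler products

Let $\Lambda_j=\log|F_j|$ and $W_j=j-\Lambda_j$. Let $\mathbb P_t$ be the product measure with density $|F_j(t)|^2/\Pi_j$ on each $\mathcal F_j$. For $\xi_p=\log|E_p|$, Taylor expansion gives $\xi_p\ll p^{-1/2}$ and
$$\mathbb E\xi_p(t)=-\frac{\kappa\cos(2t\log p)}{2p},$$
$$\operatorname{Cov}(\xi_p(s),\xi_p(t))=\frac{\cos((s-t)\log p)+\kappa\cos((s+t)\log p)}{2p}+O(p^{-3/2}).$$
Under $\mathbb P_t$ the mean of $\xi_p(t)$ increases by twice its variance, and its variance is unchanged, both up to $O(p^{-3/2})$. Over $e^{j-1}<\log p\le e^j$, the prime number theorem gives
$$\sum p^{-1}=1+O(e^{-j}),\qquad \sum p^{-1-iv}\ll\min\big(1,(|v|+|v|^{-1})e^{-j}\big).$$
Summing these estimates and using Hoeffding's inequality yields the following facts.

**(E1)** The increments of $W_j(t)$ are independent and uniformly sub-Gaussian under both $\mathbb P$ and $\mathbb P_t$. Under $\mathbb P_t$, a sum of any $N$ of them has mean $O(\ell(t))$ and variance $N/2+O(\ell(t))$.

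**(E2)** $\mathbb Ee^{2|\Lambda_j(t)|}\le e^{j+O(\ell(t))}$. For $k\ge1$ and $r=1,2$,
$$\|\Lambda_j(t)\|_k\ll\sqrt k\,(j+1),\qquad \|\partial_t^r\log F_j(t)\|_k\ll\sqrt k\,e^{rj}.$$
These two norm bounds also hold under $\mathbb P_t$.

**(E3)** Put $D_{i,j}=e^{2(\Lambda_j-\Lambda_i)-(j-i)}$. If $s_1,\dots,s_r$ lie in a fixed compact subset of $\mathbb D$ and are $e^{-i}$-separated, then $\mathbb E\prod_\nu D_{i,j_\nu}(s_\nu)\ll_r1$ for all $j_\nu\ge i$.

### Ballot estimates

**Lemma 2.1.** *Let $t\ne0$, $j\ge0$, $b\ge\ell(t)$ and $U_i=W_{j+i}(t)-W_j(t)$. Let $\mathcal A$ be the event that $U_i\ge-b-i^c$ for all $i\le N$. With absolute constants:*

*(a) $\mathbb P_t(\mathcal A)\ll b/\sqrt{N+1}$.*

*(b) $\sum_{i=i_0}^N\mathbb P_t(\mathcal A,\ U_i\le b+i^c)\ll b^4(i_0+1)^{-c}/\sqrt{N+1}$.*

*(c) For fixed $t,j$ and $g_i=O(i^c)$, the quantity $\sqrt N\,\mathbb P_t(U_i>g_i,\ 1\le i\le N)$ converges. The limit is at least $1$ if every $g_i\le-C\ell(t)$, for a suitable absolute $C$.*

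*Proof.* (a) Let $\Sigma_i=Y_1+\dots+Y_i$ be the centred walk. Let $T$ be the first $i$ with $\Sigma_i<-Cb-i^c$, and put $p_N=\mathbb P_t(T>N)\ge\mathbb P_t(\mathcal A)$. Harris's correlation inequality and optional stopping give
$$p_N\,\mathbb E_t\Sigma_N^+\le\mathbb E_t[\Sigma_N^+;T>N]\le\mathbb E_t[-\Sigma_T;T\le N]+(Cb+N^c)p_N.$$
We have $-\Sigma_T\le Cb+2T^c+\sum_i|Y_i|1_{|Y_i|>i^c}$, and the last sum has bounded mean. Also $\mathbb E_t\Sigma_N^+\gg\sqrt N$ unless $N\ll\ell(t)$. In either case
$$\sqrt N\,p_N\ll b+\sum_{i<N}(i+1)^{c-1}p_i.$$
Using $p_i\le1$ gives $p_N\ll bN^{-2/5}$. Inserting this again gives (a). The same proof applies to increments that are negated and taken in reverse order.

(b) Put $b'=b+i^c$ and cut $[0,i]$ into thirds. On the event in question:

- the walk stays above $-b'$ in the first third;
- $U_h-U_i\ge-2b'$ for $h$ in the last third;
- the increment over the middle third lies in an interval of length $2b'$ determined by the other two thirds;
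- $U_{i+h}-U_i\ge-2b'-h^c$ for $h\le N-i$.

By (a) and the Berry–Esseen theorem, the probability is $\ll b'^4(i+1)^{-3/2}(N-i+1)^{-1/2}$. Sum over $i$.

(c) We use [DSW, Theorem 2]. Consider a centred walk with independent nondegenerate increments satisfying Lindeberg's condition, and put $B_N^2=\operatorname{Var}\Sigma_N$. Let $T$ be the first time it is at or below a boundary of size $o(B_N)$. If $\mathbb P(T>N)>0$ for all $N$, then
$$\mathbb P(T>N)\sim\sqrt{2/\pi}\;\mathbb E[-\Sigma_T;T\le N]/B_N.$$
In our case $B_N^2\sim N/2$. Moreover $\mathbb E_t|\Sigma_T|<\infty$, by (a) and the overshoot bound above. So the limit exists; it is zero if survival is impossible. If every $g_i\le-C\ell(t)$, then survival is possible and $-\Sigma_T\ge1$. ∎

### Barriers

Fix a smooth nondecreasing $\psi$, equal to $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$, with $\widehat{\psi'}(\xi)\ll e^{-\sqrt{|\xi|}}$. For a large parameter $A\ge A_0$ and $J\ge1$, define
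$$\mathcal B_A(t,n)=\{W_j(t)\ge-A\ell(t)-j^c\text{ for }0\le j\le n\},\qquad w_{J,n}(t)=\prod_{j=J}^n\psi(W_j(t)-j^c).$$
Lemma 2.1 gives
$$\sqrt n\,\mathbb P_t(\mathcal B_A(t,n))\ll A\ell(t),\qquad \sqrt n\,\mathbb P_t(\mathcal B_A(t,n),\,w_{J,n}(t)\ne1)\ll(A\ell(t))^4J^{-c}. \tag{2.2}$$
Let $\mathcal T_n=\{1/n\le|t|\le n\}$, $\Omega_{A,n}=\bigcap_{t\in\mathcal T_n}\mathcal B_A(t,n)$ and $\Omega_A=\bigcap_n\Omega_{A,n}$.

Let $\widetilde\Lambda_j$ be the series for $\Lambda_j$ restricted to prime powers $p^k$ with $k\le n^3$. For $j\le n$ it is a polynomial of length $\exp(2n^3e^n)$. It and its derivative differ from $\Lambda_j$ and $\Lambda_j'$ by $O(2^{-n^3/3})$, uniformly.

**Lemma 2.2.** *We have $\mathbb P(\Omega_A^c)\ll e^{-A}$. If $A\le n$ and $n^{30}e^n\le\log Q$, then also $\mathbb P_Q(\Omega_{A,n}^c)\ll e^{-A}$.*

*Proof.* The set $\{\ell(t)=\ell\}$ consists of at most four intervals $I$, of lengths $e^{O(\ell)}$. Take $k=\lfloor j+A\ell+j^c\rfloor-1$ and use
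$$\sup_I\Lambda_j^{2k}\le\frac1{|I|}\int_I\Lambda_j^{2k}+2k\int_I|\Lambda_j|^{2k-1}|\Lambda_j'|.$$
By (E2), $\mathbb E\Lambda_j^{2k}\le(k/e)^{2k}e^{j+O(\ell)}$. The inequalities of Hölder and Markov then give
$$\mathbb P(\sup_I\Lambda_j>k)\ll k\,e^{2j-2k+O(\ell)}\ll k\,e^{-2j^c-2A\ell+O(\ell)}.$$
Sum over $j$ and $\ell$.

In the family, use $\widetilde\Lambda_j$ instead. There $k\le n^2$, so by (2.1) the $2k$-th moments of $\widetilde\Lambda_j$ and $\widetilde\Lambda_j'$ are at most twice their model values. ∎

## 3. The chaos measure

Put $m_n^J=w_{J,n}^2m_n$. Limit measures are constructed on $\mathbb R\setminus\{0\}$ and given no mass at $0$.

**Proposition 3.1.** *There are nonatomic random measures $m^J\uparrow m$ with the following properties.*

*(a) For $h\in C_c(\mathbb R\setminus\{0\})$, $m_n^J(h)\to m^J(h)$ in $L^r$ for every $r<\infty$.*

*(b) Let $h\ge0$ be continuous with $\int h\ell<\infty$. Then $m_n(h)\to m(h)$ in probability, and*
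$$\mathbb E[m(h);\Omega_A]\ll A\int h\ell. \tag{3.1}$$
*If $h\ne0$, then $m(h)>0$ almost surely.*

*Proof.* Fix $J$ and a compact $I\not\ni0$; constants may depend on both. Let $h$ be bounded, real and supported in $I$. For $J\le j\le n$,
$$M_j:=\mathbb E[m_n^J(h)\mid\mathcal F_j]=\frac1{2\pi}\int h\,\frac{|F_j|^2}{\Pi_j}\,w_{J,j-1}^2\,f_{j,t}(W_j(t))\,dt,$$
where
$$f_{j,t}(b)=\sqrt n\,\mathbb E_t\prod_{i=j}^n\psi(b+W_i-W_j-i^c)^2.$$
Lemma 2.1(a),(b) and $n\le j(n-j+1)$ give $|f_{j,t}(b)|+|f'_{j,t}(b)|\ll(j+|b|)^5$, uniformly in $n$. In particular $|M_j|\ll_j\int|h|$.

**Martingale increments.** Let $j>J$ and $e^{j-1}<\log p\le e^j$. Then $\partial_{\theta_p}M_j=\int\Xi\,\partial_{\theta_p}\xi_p\,dt$, where $\Xi$ is real, does not depend on the choice of $p$, and satisfies
$$|\Xi|\ll|h|\,w_{J,j-1}^2\,e^{j-2W_j}(j+|W_j|)^5.$$
Therefore
$$\sum_p|\partial_{\theta_p}M_j|^2\ll\sum_p\Big(\frac{|\widehat\Xi(\log p)|^2}p+\frac{\|\Xi\|_{L^1}^2}{p^2}\Big)\ll e^{-j}\int\Xi^2.$$
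The last step uses $\sum_{v\le\log p\le v+1}1/p\ll1/v$ and $\sum_{v\in\mathbb Z}\sup_{[v,v+1]}|\widehat\Xi|^2\ll\int(1+t^2)\Xi^2$.

Each $\theta_p$ has the law of a Lipschitz function of a standard Gaussian. So the dimension-free Gaussian Poincaré inequality $\|Y-\mathbb EY\|_{2r}\ll_r\||\nabla Y|\|_{2r}$ [Pi] applies conditionally on $\mathcal F_{j-1}$. With Minkowski's inequality and (E1), it gives
$$\begin{aligned}\mathbb E[|M_j-M_{j-1}|^{2r}\mid\mathcal F_{j-1}]^{1/r}&\ll_r\int h^2w_{J,j-1}^4\,e^{j-4W_{j-1}}(j+|W_{j-1}|)^{10}\,dt\\&\ll j^{-4}m_{j-1}^J(h^2).\end{aligned}$$
Here we used that $W_{j-1}\ge(j-1)^c$ on the support of $w_{J,j-1}$. Hence
$$\|M_j-M_{j-1}\|_{2r}^2\ll_r j^{-4}\|m_{j-1}^J(h^2)\|_r.$$
The bound on $M_J$ gives $\mathbb Em_n^J(h^2)\ll\int h^2$. Induction on $r=1,2,4,\dots$ now shows that $m_n^J(I)$ is bounded in every $L^r$. The case $r=1$ also gives
$$\|m_n^J(h)-M_j\|_2^2\ll j^{-3}\int h^2. \tag{3.2}$$

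**Convergence.** The function $\psi^2$ is the distribution function of a random variable in $[0,1]$. Thus $f_{j,t}(b)/\sqrt n$ is an average of survival probabilities over random boundaries. By Lemma 2.1(a),(c) and dominated convergence, $f_{j,t}(b)$ converges as $n\to\infty$. So $M_j$ converges boundedly for each fixed $j$. With (3.2) and the moment bounds, this proves (a).

Cover $I$ by intervals $I'$ of length $\rho$ with bounded overlap. By (3.2), $\sum_{I'}\mathbb Em_n^J(I')^2\ll j^{-3}+O_j(\rho)$. Letting $n\to\infty$, $\rho\to0$ and $j\to\infty$ in turn shows that $m^J$ has no atoms.

The $m^J$ increase with $J$; let $m$ be their supremum. By (2.2),
$$\mathbb E[m_n(h);\Omega_A]\ll A\int h\ell,\qquad \mathbb E[(m_n-m_n^J)(I);\Omega_A]\ll_I A^4J^{-c},$$
with constants independent of $J$ and $n$. Together with Lemma 2.2, these give the convergence in (b) and the bound (3.1).

**Positivity.** By Lemma 2.1(c) and (2.2), $\lim_n\sqrt n\,\mathbb E_tw_{J,n}^2\ge1/2$ on $I$ when $J$ is large. So $\mathbb P(m(h)>0)>0$. Each Euler factor is bounded above and below, so $\{m(h)>0\}$ is a tail event. It therefore has probability one. ∎

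By (3.1) and Lemma 2.2, $\mathbb EV^q<\infty$ for $0<q<1$.

## 4. Second and fourth moments of the limit

Let $x\le Q^{1-\varepsilon}$ be large. Let $n=n(x)$ be the largest integer with $n^{30}e^n\le\log x$, so that $n\sim\log\log x$. Put $y=\exp(e^n)$ and $\delta=\varepsilon/20$. Call an integer *smooth* if its prime factors are all at most $y$, and *rough* if they all exceed $y$.

Fix a $C^\infty$ function $0\le\eta\le1$, supported in $[1-3\delta,1+3\delta]$ and equal to $1$ on $[1-2\delta,1+2\delta]$. Define
$$F^\flat(t)=\sum_{\substack{d\le x^\delta\\ d\text{ smooth}}}\frac{X(d)}{d^{1/2+it}},\qquad R(t)=\sum_{l\text{ rough}}\eta\Big(\frac{\log l}{\log x}\Big)\frac{X(l)}{l^{1/2+it}},$$
$$Z_x(\phi;w)=\frac{n^{1/4}}{2\pi}\int_{\mathcal T_n}\phi\,w\,F^\flat R\,x^{it}dt,\qquad Z_x(\phi)=Z_x(\phi;1).$$

All mixed moments of the $X(l)$ are nonnegative. Comparison with $\prod_{p\le x^2}E_p(0)$ therefore bounds every fixed $L^r$ norm of $F^\flat$, $F_n$ and $R$ by $e^{O(n)}$. Rankin's trick with exponent $1/\log y$, followed by interpolation, gives
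$$\sum_{\substack{d>x^\delta\\ d\text{ smooth}}}\frac1d\ll e^{-n^{20}},\qquad \|F^\flat(t)-F_n(t)\|_r\ll_r e^{-n^3}. \tag{4.1}$$

### From sums to integrals

For a weight $\Phi$ on $(0,\infty)$, put
$$\phi(t)=\int_0^\infty\Phi(s)s^{-1/2+it}ds,\qquad s_\Phi(x)=x^{-1/2}\sum_la(l)\Phi(l/x).$$
Call $\Phi$ *admissible* if it is the indicator of an interval $(0,e^u]$, or if it is continuous, bounded and rapidly decaying at infinity with $\phi$ Schwartz. The weight $1_{(0,1]}$ has transform $\phi_0(t)=1/(\frac12+it)$.

**Lemma 4.1.** *For fixed admissible $\Phi$, we have $\mathbb E_Q|n^{1/4}s_\Phi(x)-Z_x(\phi)|^2\ll n^{-1/2}\log n$.*

*Proof.* The coefficient of $X(l)$ in $n^{-1/4}Z_x(\phi)$ is
$$\frac{\beta(l)}{2\pi\sqrt l}\int_{\mathcal T_n}\phi(t)e^{itv}dt,\qquad v=\log(x/l).$$
Here $0\le\beta\le1$ is supported on $[\sqrt x,x^{1+4\delta}]$. Also $\beta(l)=1$ if $x^{1-\delta}\le l\le x^{1+\delta}$ and the smooth part of $l$ is at most $x^\delta$.

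By Mellin inversion and integration by parts, the integral equals $2\pi\sqrt{l/x}\,\Phi(l/x)$ up to an error
$$\ll\min\big(\log n,\,1/(n|v|)\big)+\min\big(1/n,\,1/|v|\big).$$
The squares of these errors, weighted by $1/l$, sum to $O(n^{-1}\log n)$. By (4.1), $x^{-1}\sum(1-\beta(l))^2|\Phi(l/x)|^2\ll e^{-n}$. Bound the terms $l>x^{1+4\delta}$ trivially and apply (2.1) to the rest. ∎

### Transfer to the model

**Lemma 4.2.** *Let $\Psi=\prod_{i\le N}\psi(b_i-\Lambda_{j_i}(t_i))$, where $N=O(n)$, $j_i\le n$, and $b_i,t_i$ are arbitrary reals. Let $\Gamma$ be a fixed polynomial, and let $P_1,P_2$ have type $(Q^{1-\varepsilon/2},1)$. Then*
$$\mathbb E_Q[\Gamma\Psi P_1\overline{P_2}]=\mathbb E[\Gamma\Psi P_1\overline{P_2}]+O\big(e^{-n^2}\|P_1\|_4\|P_2\|_4\big).$$

*Proof.* Replace $\Lambda_{j_i}(t_i)$ by $\lambda_i=\widetilde\Lambda_{j_i}(t_i)$. Replace $\psi$ by a smooth Fourier truncation $\psi_B$ with spectrum in $[-B,B]$, where $B=n^6$. These changes alter $\Psi$ by $O(e^{-2n^2})$ uniformly.

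The function $s\mapsto\prod\psi_B(b_i-s\lambda_i)$ is bounded by $2$ and has exponential type at most $B\sum|\lambda_i|$. Let $T$ be its Taylor polynomial of degree less than $D=2n^{20}$, evaluated at $s=1$. Bernstein's inequality gives, for all angles,
$$|\Psi-T|\le O(e^{-2n^2})+T_1,\qquad T_1=\frac{2(BN)^D}{D!}\sum_i\lambda_i^D.$$
By (E2), $\|T_1\|_4\le2N(C/n^2)^D$. Hence $\|T\|_4\ll1$. Both $T$ and $T_1$ have length at most $y^{4n^{23}}=x^{o(1)}$.

Apply (2.1) to the pair $(\Gamma TP_1,P_2)$ for the main term. For the remainder, use Cauchy–Schwarz and apply (2.1) to $(T_1P_i,P_i)$ and $(P_i,P_i)$. ∎

For $\mathcal F_n$-measurable $g$, put
$$Y(g)=\frac{n^{1/4}}{2\pi}\int_{\mathcal T_n}gR\,x^{it}dt.$$
Suppose $w(t)$ is a product as in Lemma 4.2, or a difference of two such products. Consider a fixed mixed moment of variables $Z_x(\phi_i;w)$ in the family, weighted by $\Gamma$, with at most $r$ conjugated and $r$ unconjugated factors. By Lemma 4.2 and (4.1), it equals the corresponding model moment of the $Y(\phi_iwF_n)$, with error
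$$O\Big(e^{-n}\prod\|\phi_i\|_{L^2}\Big),\quad\text{provided }x^{r(1+4\delta)}\le Q^{1-\varepsilon/2}. \tag{4.2}$$
This allows $r=1$ always, $r=2$ when $x\ll Q^{1/2-\varepsilon}$, and every $r$ when $x=Q^{o(1)}$.

### Conditional moments

The fundamental lemma of the sieve shows that there are $z\Pi_n^{-1}(1+O(e^{-n^2}))$ rough integers up to any $z\ge\sqrt x$. Let $\check g(v)=\frac1{2\pi}\int_{\mathcal T_n}ge^{itv}dt$. Orthogonality, partial summation and $\|\check g'\|_{L^2}\le n\|\check g\|_{L^2}$ give
$$\mathbb E[|Y(g)|^2\mid\mathcal F_n]=\frac{\sqrt n}{\Pi_n}\int\Big(\eta\big(1-\tfrac v{\log x}\big)^2+O(e^{-n})\Big)|\check g(v)|^2dv. \tag{4.3}$$
By Plancherel this is $\ll\sqrt n\,\Pi_n^{-1}\int|g|^2$.

Let $\mathcal C$ be the space of continuous $\phi$ with $\|\phi\|_*^2=\int|\phi|^2\ell<\infty$. Let $\mathcal C_0\subset C_c^\infty(\mathbb R\setminus\{0\})$ be a countable $\mathbb Q(i)$-subspace that is closed under $\dagger$ and dense in $C_c(\mathbb R\setminus\{0\})$.

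The weight $v_A(t)=\prod_{j=0}^n\psi(W_j(t)+A\ell(t)+j^c+1)$ equals $1$ on $\mathcal B_A(t,n)$ and vanishes outside $\mathcal B_{A+1}(t,n)$. Apply (4.2), (4.3) and (2.2) with the weights $v_A$ and $v_A(1-w_{J,n})$. This gives
$$\mathbb E_Q[|Z_x(\phi)|^2;\Omega_{A,n}]\ll A\|\phi\|_*^2\qquad(\phi\in\mathcal C), \tag{4.4}$$
$$\mathbb E_Q[|Z_x(\phi)-Z_x(\phi;w_{J,n})|^2;\Omega_{A,n}]\ll_\phi A^4J^{-c}+e^{-n}\qquad(\phi\in\mathcal C_0). \tag{4.5}$$

For large $\lambda$, take $A=2\log\lambda$ in (4.4) and Lemma 2.2 if this is at most $n$. Otherwise use Chebyshev's inequality. With Lemma 4.1 we obtain
$$\mathbb P_Q(|S_a(x)|>\lambda)\ll\lambda^{-2}\log\lambda. \tag{4.6}$$

**Lemma 4.3.** *Fix $J$ and put $Y_\phi=Y(\phi w_{J,n}F_n)$ for $\phi\in\mathcal C_0$. Every mixed moment of the $Y_\phi$, conditional on $\mathcal F_n$, converges in $L^1$ to that of a centred Gaussian field with covariance $m^J(\phi_1\overline{\phi_2})$. The field is circular in the complex case. In the real case, conjugation corresponds to $\phi\mapsto\phi^\dagger$.*

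*Proof.* Let $g=\phi w_{J,n}F_n$. By (E2) under $\mathbb P_t$, we have $\mathbb E\int|g'|^2\ll\Pi_nn^2e^{2n}$. So the range $|v|\ge2\delta\log x$ in (4.3) is negligible in mean. By polarisation and Proposition 3.1(a), the covariances converge, in every $L^r$. In the complex case $\mathbb E[Y_{\phi_1}Y_{\phi_2}\mid\mathcal F_n]=0$. In the real case $\overline{Y_\phi}=Y_{\phi^\dagger}$. It remains to prove Wick's formula asymptotically.

Let $E=\prod_{y<p\le x^2}E_p$. By Fourier inversion of $\eta$,
$$R(t)=\int\omega(s)E(t+s)\,ds,\qquad \omega(s)=(\log x)\,\omega_0(s\log x),$$
where $\omega_0$ is Schwartz and $\int\omega=\eta(0)=0$. At a cost $O_C(e^{-Cn})$ in $L^1$, for any $C$, we may assume that $\omega$ is supported in $[-1,1]$ and still has integral zero. Then $Y(g)=\frac{n^{1/4}}{2\pi}\int\tilde gE$, where $\tilde g=(gx^{it})*\omega$ has bounded support and integral zero, and $\|\tilde g\|_{L^r}\ll\|g\|_{L^r}$.

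Let each $E^{(i)}$ be $E$ or $\overline E$. Expanding prime by prime gives
$$\mathbb E\prod_iE^{(i)}(t_i)=(1+O(y^{-1/2}))\prod_{i<j}(1+K_{ij}).$$
Each $K_{ij}$ is zero or has the form $K(\pm t_i\pm t_j)$, where for bounded $v$
$$K(v)=\exp\Big(\sum_{y<p\le x^2}p^{-1-iv}\Big)-1\ll n^{O(1)}\min(1,e^{-n}/|v|).$$
The $O(y^{-1/2})$ term is negligible.

Expand the product as a sum over graphs. A graph with an isolated vertex contributes zero, since $\int\tilde g=0$. For a component with $r\ge2$ vertices, keep a spanning tree and bound the other edges by $n^{O(1)}$. Hölder's inequality bounds its integral by
$$n^{O(1)}e^{-(r-1)n}\prod\|g_i\|_{L^r}\ll n^{O(1)}e^{-(r-2)n^c}\,m_n^J(I),$$
where $I$ contains the supports. Here we used $|g_i|\ll e^{n-n^c}$, which is the effect of the barrier.

Since $m_n^J(I)$ has bounded moments, every graph with a component of size at least three is negligible. The remaining graphs are the perfect matchings, and they give Wick's formula. ∎

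### The functional equation

In each subfamily of (D) and (H),
$$L_a(\tfrac12+it)=\epsilon_a\,Q_*^{-it}\gamma(t)\,\overline{L_a(\tfrac12+it)}.$$
Here $Q_*=Q$, $|\epsilon_a|=1$, and $\gamma=\gamma^\dagger$ is a unimodular gamma quotient depending only on the parity or the weight. For $\Phi\in C_c^\infty(0,\infty)$ it follows that
$$|s_\Phi(x)|=|s_{\Phi^*}(Q_*/x)|,\qquad \phi^*=\overline{\gamma\phi}. \tag{4.7}$$
The weight $\Phi^*$ is a cosine, sine or Hankel transform of $\overline\Phi$, and is admissible.

In a subfamily of (Z), take $\gamma=1$ and let $2\pi Q_*$ be the left endpoint of the interval. By Stirling's formula the functional equation holds up to a factor $1+O((1+t^2)/\log Q)$. The pole is negligible for $x\le Q$. By the classical mean square of $\zeta$, (4.7) holds with an error of mean square $O(1/\log Q)$.

**Proposition 4.4.** *Let $x\to\infty$ with $\log x\in\mathcal R$. Every subsequence has a further subsequence along which $(\theta(a),(Z_x(\phi))_{\phi\in\mathcal C})$ converges in finite-dimensional distributions to some $(\theta,Z)$. Conditionally on $\theta$, $Z$ extends to a linear map on $L^2(m)$ satisfying*
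$$\mathbb E^\theta|Z(\phi)|^2=m(|\phi|^2), \tag{4.8}$$
$$\mathbb E^\theta|Z(\phi_1)Z(\phi_2)|^2\le m(|\phi_1|^2)m(|\phi_2|^2)+m(|\phi_1\phi_2|)^2+\kappa\,m(|\phi_1^\dagger\phi_2|)^2. \tag{4.9}$$
*In the real case $\overline{Z(\phi)}=Z(\phi^\dagger)$. If $x=Q^{o(1)}$, then $Z$ is conditionally Gaussian, and circular in the complex case.*

*Proof.* By (4.4) and Lemma 2.2, the maps $Z_x$ are tight and asymptotically equicontinuous in probability for $\|\cdot\|_*$. A diagonal argument on $\mathcal C_0$ gives the limit $Z$.

Suppose first that $x\ll Q^{1/2-\varepsilon}$. Arrange also that $Z_x(\phi;w_{J,n})$ converges jointly to $Z^J(\phi)$ for all $J$ and $\phi\in\mathcal C_0$. Apply (4.2) and Lemma 4.3 with arbitrary polynomials $\Gamma\ge0$. Fourth moments pass to the limit as inequalities, by Fatou's lemma. Second moments pass as equalities, by uniform integrability. So $Z^J$ satisfies (4.8) and (4.9) on $\mathcal C_0$, with $m^J$ in place of $m$. If $x=Q^{o(1)}$, all moments pass to the limit and $Z^J$ is conditionally Gaussian.

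By (4.5), $Z^J(\phi)\to Z(\phi)$ in probability, hence almost surely along a subsequence. Given $\theta$, the fourth moments are at most $3m(|\phi|^2)^2$. Fatou's lemma and uniform integrability therefore give the assertions for $Z$ on $\mathcal C_0$.

By density they extend to $L^2(m)$. The extension agrees with $Z(\phi)$ for each $\phi\in\mathcal C$. Indeed, by (3.1), convergence in $\|\cdot\|_*$ implies convergence in $L^2(m)$ in probability.

Now let $x\ge Q^{1/2+\varepsilon}$. Extract a joint limit $Z^*$ of $Z_{Q_*/x}$; the first case applies to it. By (4.7) and Lemma 4.1, $|Z(\phi)|=|Z^*(\overline{\gamma\phi})|$ for a dense set of $\phi\in\mathcal C$, and hence for all $\phi\in\mathcal C$. Since $|\gamma|=1$, the relations (4.8) and (4.9) pass from $Z^*$ to $Z$. ∎

## 5. Critical chaos is lacunary

**Proposition 5.1.** *Let $m^{(1)},m^{(2)}$ be independent copies of $m$. Almost surely the following holds for every integer $k\ge3$. With $I=\{t\in\mathbb D:1/k\le|t|\le k\}$, there are $0<\rho<1/k$ and finite sets $\mathcal P_1,\mathcal P_2\subset I$ such that:*

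*(i) $m^{(\nu)}\big(I\setminus\bigcup_{t\in\mathcal P_\nu}[t-\rho,t+\rho]\big)\le1/k$ for $\nu=1,2$;*

*(ii) $\big|\sum_{t\in\mathcal P_1\sqcup\mathcal P_2}n_tt\big|\ge k\rho$ for all integers $n_t$ with $0<\sum|n_t|\le k$.*

*Proof.* Fix $k$. We construct such sets with probability tending to one as an integer $K\to\infty$. Put
$$K_1=K+\lfloor K^{0.6}\rfloor,\qquad K_2=K^2,\qquad B=K^{0.4},\qquad \rho=2e^{-K_1}.$$
For one copy, call $t\in I$ *marked* if $W_K(t)\le K^{0.55}$ and
$$W_j(t)\le\min_{K\le i\le K_1}W_i(t)-B\quad\text{for some }j\in(K_1,K_2].$$
Call $t$ *crowded* if some marked $t'$ satisfies $\rho<|t-t'|<2e^{-K}$.

Let $I'\subset\mathbb D$ be a compact neighbourhood of $I$. Let $\Omega'$ be the event that $\sup_{I'}|\Lambda_j'|\le K_2e^j$ for all $j\le K_2$. Apply the supremum inequality from Lemma 2.2 to $(\Lambda_j')^{2K_2}$ and use (E2). This gives $\mathbb P(\Omega')\to1$.

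Put $D_i=\sum_{j=i}^{K_2}D_{i,j}$. On $\Omega'$, every marked $t$ satisfies
$$\int_{|s-t|\le e^{-K_1}}D_i(s)\,ds\ge e^{B-i}\qquad(K\le i\le K_1). \tag{5.1}$$
Indeed, if $j$ witnesses the marking, then $D_{i,j}(s)\ge e^{j-i+2B-4}$ for $|s-t|\le e^{-j}/K_2$.

**Step 1: bounding the mass of a set.** Let $O\subset I$ be relatively open and determined by $\mathcal F_{K_2}$. Use Fatou's lemma for $m_n\to m$, and Lemma 2.1(a) after time $K_2$. For fixed $A$ this gives
$$\mathbb E[m(O);\Omega_A\cap\Omega']\ll\int_I\mathbb E_t\big[K_2^c+|W_{K_2}(t)|;\ t\in O,\ \mathcal B_A(t,K_2),\ \Omega'\big]dt.$$
By (E1), the event $|W_{K_2}|>K^{1.02}$ contributes $o(1)$. Hence $m(O)\to0$ in probability provided that, for each $A$,
$$\sup_{t\in I}\mathbb P_t\big(t\in O,\ \mathcal B_A(t,K_2),\ \Omega'\big)=o(K^{-1.02}). \tag{5.2}$$

**Step 2: unmarked points.** If $t$ is unmarked, then one of the following holds:

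- $W_K>K^{0.55}$;
- $\min_{K\le i\le K_1}W_i<W_K-B$;
- $W_j\ge W_K-2B$ for all $j\in[K,K_2]$.

By (E1), the first two events have $\mathbb P_t$-probability $O(\exp(-K^{0.05}))$. By Lemma 2.1(a), the third event together with $\mathcal B_A(t,K)$ has probability $\ll K^{-1/2}BK_2^{-1/2}=K^{-1.1}$. So (5.2) holds for the unmarked set.

**Step 3: crowded points.** Suppose $t$ is crowded by $t'$. Choose $i\in(K,K_1]$ with $2e^{-i}<|t-t'|\le2e^{1-i}$. On $\Omega'$, (5.1) gives
$$\int_{e^{-i}\le|s-t|\le7e^{-i}}D_i(s)\,ds\ge e^{B-i}.$$
For these $s$, (E3) gives $\mathbb E_tD_{i,j}(s)\asymp\mathbb E[D_{i,j}(s)D_{i,j}(t)]\ll1$. So the integral has $\mathbb P_t$-mean $O(K_2e^{-i})$. By Markov's inequality and a sum over $i$, the probability in (5.2) is $O(K^3e^{-B})$.

For each copy, let $\mathcal P_\nu$ be a maximal $2e^{-K}$-separated set of marked, uncrowded points. Every marked, uncrowded point is at distance less than $2e^{-K}$ from $\mathcal P_\nu$, hence at distance at most $\rho$. By Steps 2 and 3, (i) holds with probability $1-o(1)$.

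**Step 4: no short relations.** Let $\mathcal H_\nu=\{s\in I':W_K^{(\nu)}(s)\le K^{0.55}+1\}$. Since $\mathbb Ee^{-2W_K}\asymp e^{-K}$, with probability $1-o(1)$ both sets have Lebesgue measure at most $\exp(-K+3K^{0.55})$. Condition on $\mathcal F_K$ for both copies, and assume this bound.

Fix $r\le k$, nonzero integers $n_1,\dots,n_r$ with $\sum|n_i|\le k$, and labels $\nu_i\in\{1,2\}$. Let $\mathcal S$ be the set of $s\in\prod\mathcal H_{\nu_i}$ such that $|\sum n_is_i|\le2k\rho$ and coordinates with equal labels are $e^{-K}$-separated. Put
$$N=\int_{\mathcal S}\prod_iD_K^{(\nu_i)}(s_i)\,ds.$$
The linear condition confines one coordinate to an interval of length $O(\rho)$. By (E3), the conditional mean of $N$ is therefore
$$\ll K_2^r\,\rho\,\exp\big((r-1)(-K+3K^{0.55})\big)=o(e^{-rK}).$$

Suppose that $\Omega'$ holds for both copies and that distinct labelled points $t_i\in\mathcal P_{\nu_i}$ satisfy $|\sum n_it_i|<k\rho$. Then $\mathcal S$ contains the box $|s_i-t_i|\le e^{-K_1}$, and (5.1) gives $N\ge e^{-rK}$. By Markov's inequality this has probability $o(1)$. There are $O_k(1)$ choices of $r$, $n_i$ and $\nu_i$, so (ii) holds with probability $1-o(1)$. ∎

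## 6. Gaussianity from four moments

Fix a bounded $\phi\in\mathcal C$, with $\phi^\dagger=\phi$ in the real case. Fix a bounded Lipschitz function $g$ on $\mathbb C^2$. With $G_1,G_2$ independent copies of $G$, put
$$\bar g(v_1,v_2)=\mathbb Eg(\sqrt{v_1}G_1,\sqrt{v_2}G_2).$$

**Proposition 6.1.** *Fix nonatomic measures $m^{(1)},m^{(2)}$ as in Proposition 5.1, with $v_\nu=m^{(\nu)}(|\phi|^2)<\infty$. Let $Z^{(\nu)}$ be random linear maps on $L^2(m^{(\nu)})$ satisfying (4.8), (4.9) and, in the real case, the conjugation rule. Then, uniformly over such maps,*
$$\mathbb E\Big|\frac1H\int_0^Hg\big(Z^{(1)}(e^{iut}\phi),Z^{(2)}(e^{iut}\phi)\big)du-\bar g(v_1,v_2)\Big|\to0\qquad(H\to\infty).$$

*Proof.* Take $k$ large and choose $\rho,\mathcal P_\nu$ from Proposition 5.1. Below, $o(1)$ refers to $k\to\infty$ and is uniform in $u$ and in the maps.

Let $\sigma_\nu=|\phi|^2m^{(\nu)}$ and $I_s=[s-\rho,s+\rho]$. By (ii), the intervals $I_s$ with $s\in\mathcal P_\nu$ are disjoint. Put
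$$b_s=Z^{(\nu)}(e^{iut}\phi1_{I_s}).$$
Since $\sigma_\nu$ is finite and nonatomic, (4.9) gives $\sum\mathbb E|b_s|^4\le3\sum\sigma_\nu(I_s)^2=o(1)$. By (4.8) and (4.9), distinct $|b_s|^2$ have nonpositive covariance. With (i), it follows that, in probability,
$$\sum_{s\in\mathcal P_\nu}|b_s|^2=\sigma_\nu(\mathbb D)+o(1),\qquad \sum_{s\in\mathcal P_\nu}|b_s|^4=o(1). \tag{6.1}$$

Let $U_0$ be an independent random variable with density proportional to $(\sin(v/4)/v)^4$. It has finite variance, and its characteristic function vanishes outside $(-1,1)$. Put $U=U_0/(k\rho)$. By (4.8) and (i),
$$\mathbb E\Big|Z^{(\nu)}(e^{i(u+U)t}\phi1_{\mathbb D})-\sum_{s\in\mathcal P_\nu}b_se^{isU}\Big|^2\le o(1)+v_\nu\rho^2\,\mathbb EU^2=o(1). \tag{6.2}$$

By (ii), the variables $e^{isU}$, for $s\in\mathcal P_1\sqcup\mathcal P_2$, have the same mixed moments of degree at most $k$ as independent uniform points on the circle. Condition on the $b_s$. By (6.1), every fixed mixed moment of the two trigonometric sums in (6.2) converges in probability to that of independent circular Gaussians with variances $\sigma_\nu(\mathbb D)$.

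In the real case, $Z^{(\nu)}(e^{iut}\phi)=2\operatorname{Re}Z^{(\nu)}(e^{iut}\phi1_{\mathbb D})$ and $\sigma_\nu(\mathbb D)=v_\nu/2$. Write $g_u$ for the integrand in the proposition. In both cases, the method of moments and (6.2) give
$$\sup_u\mathbb E\big|\mathbb E_U\,g_{u+U}-\bar g(v_1,v_2)\big|=o(1).$$
Finally, the averages of $g_u$ and $\mathbb E_Ug_{u+U}$ over $[0,H]$ differ by $O(\mathbb E|U|/H)$. Let $H\to\infty$ and then $k\to\infty$. ∎

## 7. Proofs of the theorems

### Proof of Theorem 2

By Lemma 4.1, every limit in law of $S_a(x)$ has the form $Z(\phi_0)$, with $Z$ as in Proposition 4.4. We have $m(|\phi_0|^2)=V$. By (4.6), $|S_a(x)|^{2q}$ is uniformly integrable for $q<1$.

Part (a) follows from the Gaussian assertion of Proposition 4.4. The same proof applies to $X$ itself, for which (2.1) is exact.

For (b), we have $\mathbb E^\theta|Z(\phi_0)|^2=V$ and $\mathbb E^\theta|Z(\phi_0)|^4\le3V^2$. Hölder's inequality gives
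$$3^{q-1}V^q\le\mathbb E^\theta|Z(\phi_0)|^{2q}\le V^q.$$
Take expectations. ∎

### Proof of Theorem 1

For fixed $j$, $m_j(|\phi_0|^2)$ is a continuous function of finitely many angles. Let $V_Q(a)$ be its value at $\theta(a)$, with $j=j(Q)\to\infty$ so slowly that $(\theta(a),V_Q(a))\Rightarrow(\theta,V)$. This is possible uniformly over subfamilies, by (2.1) and Proposition 3.1.

First let $\mathcal I\subset\mathcal R$. Take independent members $a,a'$ of the subfamily, and put
$$\Delta(x,H)=\mathbb E_{a,a'}\Big|\frac1H\int_0^Hg\big(S_a(xe^u),S_{a'}(xe^u)\big)du-\bar g\big(V_Q(a),V_Q(a')\big)\Big|^2.$$
For each fixed $u$, Lemma 4.1 gives $S_a(xe^u)-Z_x(e^{iut}\phi_0)\to0$ in probability. Expand the square and use dominated convergence. Along any subsequence from Proposition 4.4, $\Delta(x,H)$ converges to the same expression for two independent copies of $(\theta,Z)$.

Apply Proposition 6.1 conditionally on the angles. It is uniform in the maps, and the law of the angles does not depend on the subsequence. Hence
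$$\lim_{H\to\infty}\limsup_{Q\to\infty}\sup_{\log x\in\mathcal I}\Delta(x,H)=0.$$
Cutting $\mathcal I$ into intervals of length $H$ gives
$$\mathbb E_{a,a'}\Big|\mathbb E_u\,g\big(S_a(e^u),S_{a'}(e^u)\big)-\bar g\big(V_Q(a),V_Q(a')\big)\Big|\to0. \tag{7.1}$$

Let $h$ range over a countable convergence-determining set of bounded real Lipschitz functions. Taking $g(z,z')=h(z)$ in (7.1) proves (a).

For (b), take $g(z,z')=(h(z)-c_h)(h(z')-c_h)$, where $c_h=\mathbb Eh(\sqrt VG)$. The mean of the $\bar g$ term tends to zero, so
$$\mathbb E_u\big(\mathbb E_Qh(S_a(e^u))-c_h\big)^2\to0.$$
By convexity this passes from the subfamilies to the full family. Markov's inequality and a diagonal argument give the set $\mathcal E_Q$, and (4.6) gives the moments.

The case $\mathcal I=[2,\log Q]$ follows by letting $\varepsilon\to0$ sufficiently slowly. ∎

**Remark.** Both proofs apply to every admissible weight $\Phi$, real-valued in case (H), with $V$ replaced by $m(|\phi|^2)$. For forms of weight $k$, the choice $\Phi(s)=s^{(k-1)/2}e^{-2\pi s}$ gives the same results for $(\log\log x)^{1/4}x^{-k/2}f(i/x)$. These are the values near the cusp studied in [HLW].

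### Proof of Theorem 3

Let $\mu_Q$ be the measure in the theorem. Take $\Phi\in C_c^\infty(0,\infty)$, real-valued in case (H). Plancherel's theorem and (4.7) give
$$\mu_Q(|\phi|^2)=\frac{\sqrt{\log\log Q}}{\log Q}\int_{-\infty}^{\frac12\log Q_*}\big(|s_\Phi(e^u)|^2+|s_{\Phi^*}(e^u)|^2\big)du.$$
In (Z) this holds up to $o(1)$ in probability. There we apply Plancherel to the integrals on the critical line and to the error in the functional equation. The pole is negligible in the displayed range.

Work on $\Omega=\Omega_{A,n(\sqrt{Q_*})}$. This event has probability $1-O(e^{-A})$ and is contained in $\Omega_{A,n}$ for every smaller $n$. Let $s$ denote $s_\Phi$ or $s_{\Phi^*}$.

The range $u\le u_0$, for fixed large $u_0$, contributes $o(1)$ trivially. For larger $u$, Lemma 4.1 and (4.4) give
$$\mathbb E_Q[|s(e^u)|^2;\Omega]\ll A/\sqrt{\log u}.$$
So for small $\varepsilon'>0$, the $u$ outside $\mathcal I=[\varepsilon'\log Q,(\frac12-\varepsilon')\log Q]$ contribute $O(A\varepsilon')$ in mean on $\Omega$.

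For $u\in\mathcal I$, the variables $1_\Omega\sqrt{\log u}\,|s(e^u)|^2$ are uniformly integrable as $Q\to\infty$. Indeed, Lemma 4.1, (4.4) and (4.5) approximate $1_\Omega n^{1/4}s(x)$ in $L^2$ by variables $1_\Omega Z_x(\phi_1;w_{J,n})$ with $\phi_1\in\mathcal C_0$. These are bounded in $L^4$, by (4.2) and Lemma 4.3.

Apply (7.1) to the weights $\Phi$ and $\Phi^*$ with $g=\min(|z|^2,M)$. Let $M\to\infty$, $\varepsilon'\to0$ and $A\to\infty$ in turn. Since $|\phi^*|=|\phi|$, we obtain
$$\mu_Q(|\phi|^2)-m_{j(Q)}(|\phi|^2)\to0\quad\text{in probability,}$$
provided $j(Q)$ grows slowly enough. Hence $\mu_Q(|\phi|^2)\Rightarrow m(|\phi|^2)$, jointly for any countable set of such weights.

Choose $\Phi$ so that $\phi$ has no real zero. This can be done by multiplying a nonzero $\Phi(s)$ by a suitable power $s^\sigma$. Apply the convergence just proved to
$$\phi,\qquad it\phi,\qquad (1+\alpha e^{ivt})\phi\quad(v\in\mathbb Q,\ \alpha\in\{1,i\}).$$
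In case (H) the measures are even, and $\alpha=1$ suffices. The first two functions show that the random finite measures $|\phi|^2\mu_Q$ are tight. The others identify their limiting Fourier transforms at all rational points. Thus $|\phi|^2\mu_Q\Rightarrow|\phi|^2m$. Dividing by $|\phi|^2$ completes the proof. ∎
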